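\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\I}{\mathbf{I}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\agg}{agg}
\newcommand{\eps}{\varepsilon}

\title{A container dichotomy for hereditary families of hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cliques of any $n$-vertex $k$-uniform hypergraph can be covered by $n^{O(\log n)}$ almost complete vertex sets. For graphs, several recent results show that forbidding induced subgraphs reduces this number considerably. We determine the possible behaviour in every uniformity. For each hereditary family of $k$-uniform hypergraphs, either polynomially many sets suffice or $n^{\Theta(\log n)}$ are needed. The first case occurs exactly when a positive density of large cliques forces an almost complete set of linear size, and this qualitative property always holds with polynomial bounds if it holds at all. Our main tool is a container theorem for arbitrary set systems, proved by an entropy argument that works on many scales at once. We give applications to hypergraphs whose links have bounded VC-dimension and to graphs with a forbidden induced subgraph.
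\end{abstract}

\section{Introduction}

This paper studies the container method in hereditary families of hypergraphs. Fix $k\ge2$, and call a $k$-uniform hypergraph a \emph{$k$-graph}. A set $X$ of vertices is a \emph{clique} if all its $k$-subsets are edges, and it is \emph{$\eps$-dense} if at least $(1-\eps)\binom{|X|}{k}$ of them are. A $k$-graph may have exponentially many maximal cliques, but they cluster inside far fewer dense sets. An \emph{$\eps$-aggregator} is a collection of $\eps$-dense sets such that every clique is contained in one of them.

A family $\cG$ of $k$-graphs is \emph{hereditary} if it is closed under isomorphisms and induced subhypergraphs. Let $\agg_{\cG}(n,\eps)$ be the least $N$ such that every member of $\cG$ with at most $n$ vertices has an $\eps$-aggregator of size at most $N$. We ask which rates of growth this function can have, and for which families it is polynomial. We first review what is known.

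\medskip\noindent
\textbf{Graphs.} Aggregators were introduced by Alon, Basu, Jain, Kaplan, \L\k{a}cki and Sullivan \cite{ABJ}. They proved that $n^{O_\eps(\log n)}$ sets always suffice and that random graphs require this many. Bourneuf, Crane, McKellips, Sullivan and Thomass\'e \cite{BCMST} began the study of hereditary families. They obtained polynomial bounds for graphs of bounded VC-dimension, comparability graphs and graphs with a forbidden induced forest, among others. For every hereditary family other than that of all graphs they proved the bound $n^{O(\log\log n)}$, and conjectured a polynomial one.

\medskip\noindent
\textbf{Hypergraphs.} The container method \cite{BMS,KW,ST} gives $\agg_\cG(n,\eps)\le n^{O(\log n)}$ in every uniformity (see Lemma~\ref{lem:basic}). For $k\ge3$, forbidding an induced subhypergraph need not improve this. Indeed, the $k$-graph formed by the $k$-cliques of a graph never has $k+1$ vertices spanning exactly $k$ edges, yet it inherits the lower bound from random graphs. There are also natural candidates for intermediate growth, as the cliques of a random $k$-graph have only $O((\log n)^{1/(k-1)})$ vertices. We know of no previous classification for any $k\ge 3$.

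\medskip\noindent
\textbf{Further related work.} Qualitative properties of hereditary families sometimes upgrade themselves to polynomial ones. For example, if the $K_{s,s}$-free members of a hereditary family of graphs have average degree bounded in terms of $s$, then the bound can be taken polynomial in $s$. This was proved by Gir\~ao and Hunter \cite{GH}; see also \cite{BBCD}. Our main theorem is a statement of the same kind.

\subsection{Main results}

All logarithms are to base $2$, and $\eps$ always lies in $(0,1/2]$. We show that there is no intermediate growth.

\begin{theorem}\label{thm:main}
For a hereditary family $\cG$ of $k$-graphs, the following are equivalent.
\begin{itemize}
\item[(i)] For every $\eps$ there is $C$ such that $\agg_\cG(n,\eps)\le n^C$ for all $n\ge2$.
\item[(ii)] For every $\eps$ there are infinitely many $n$ with $\agg_\cG(n,\eps)<n^{(\log n)/100}$.
\item[(iii)] For every $\eps$ there is $r$ with the following property. For every $\gamma\in(0,1]$ there is $\delta>0$ such that each $n$-vertex $G\in\cG$ with at least $\gamma n^r$ cliques of size $r$ has an $\eps$-dense set of size at least $\delta n$.
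\item[(iv)] Statement (iii) holds with $\delta=(\gamma/2)^C$, where $C$ depends only on $\cG$ and $\eps$.
\end{itemize}
If these conditions fail, then $\agg_\cG(n,\eps)=n^{\Theta(\log n)}$ for every sufficiently small fixed $\eps$.
\end{theorem}

The main ingredient concerns arbitrary set systems. Given a real number $w\ge1$, define the \emph{excess} of a finite set $A$ by
\[e(A)=\log\max\{1,|A|/w\}.\]
Let $\cQ$ be a family of sets. An \emph{$(\eta,w)$-free $r$-tuple} of $\cQ$ is a random tuple $(x_1,\dots,x_r)$ of distinct elements, always contained in some member of $\cQ$, for which there are fixed sets $A_i\ni x_i$ with
\[e(A_1)\ge\dots\ge e(A_r)\ge 1/\eta\quad\text{and}\quad \Ent(x_i\mid x_1,\dots,x_{i-1})\ge\log|A_i|-\eta\, e(A_i)\quad\text{for all }i.\]
Here $\Ent$ is Shannon entropy. Free tuples are an entropic relative of the superspread hypergraphs of Hunter, Milojevi\'c, Sudakov and Tomon \cite{HMST}, with each coordinate measured on its own scale.

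\begin{theorem}\label{thm:containers}
For all $r\ge1$ and $\eta\in(0,1]$ there is $C$ such that the following holds for every $n\ge2$ and $w\ge1$. If a family $\cQ$ of subsets of an $n$-element set has no $(\eta,w)$-free $r$-tuple, then there are at most $n^C$ sets, each of size at most $Cw$, such that every member of $\cQ$ is contained in one of them.
\end{theorem}

Under this hypothesis, one round of the usual container argument reduces the excess by a constant factor and multiplies the number of containers by $n^{O(1)}$. Iterating gives $n^{O(\log\log n)}$ containers. The content of Theorem~\ref{thm:containers} is that all the rounds together cost only a polynomial factor.

\subsection{Applications}

Since condition (iii) asks for no particular dependence of $\delta$ on $\gamma$, it can be checked with any regularity lemma, however poor its bounds. The \emph{link} of a $(k-2)$-set $S$ in a $k$-graph is the graph of pairs that form an edge together with $S$. The VC-dimension of a graph is that of its family of neighbourhoods.

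\begin{corollary}\label{cor:links}
For all $k,d$ and $\eps$ there is $C$ such that every $k$-graph on $n\ge2$ vertices whose links have VC-dimension at most $d$ has an $\eps$-aggregator of size at most $n^C$.
\end{corollary}

Theorem~\ref{thm:main} also applies to induced subgraphs other than cliques.

\begin{corollary}\label{cor:F}
Let $F$ be a graph on $k$ vertices and let $\mathcal C$ be a hereditary family of graphs. Consider covering the induced-$F$-free vertex sets of an $n$-vertex member of $\mathcal C$ by sets in which at most an $\eps$-fraction of the $k$-subsets induce $F$. Either $n^{O_\eps(1)}$ sets suffice for every $\eps$, or $n^{\Theta(\log n)}$ are needed in the worst case for every sufficiently small $\eps$.
\end{corollary}

Finally, the conjecture of \cite{BCMST} follows from the case $k=2$.

\begin{corollary}\label{cor:graphs}
For every graph $H$, the family of graphs with no induced copy of $H$ satisfies (i)--(iv).
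\end{corollary}

\section{Free tuples force dense sets}\label{sec:dense}

In this section we prove the following proposition, which connects our two theorems.

\begin{proposition}\label{prop:dense}
Let $\cG$ be a hereditary family of $k$-graphs satisfying (ii) or (iii). For every $\eps$ there are $r$ and $\eta\in(0,1]$ such that the following holds for all $G\in\cG$ and $w\ge1$. If the family of cliques of $G$ has an $(\eta,w)$-free $r$-tuple, then $G$ has an $\eps$-dense set of size at least $\eta w$.
\end{proposition}

The proof has three steps.
\begin{description}
\item[Step 1.] Find a graph $\Gamma$ of constant size such that every member of $\cG$ on $V(\Gamma)$ which contains the $k$-cliques of $\Gamma$ has a fairly large dense set.
\item[Step 2.] Use the free tuple to map $V(\Gamma)$ randomly into $G$, so that $k$-cliques go to edges and non-adjacent vertices can be resampled independently.
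\item[Step 3.] Tilt this distribution towards maps under which a fixed set is dense. An independent set of $\Gamma$ then gives an almost complete product distribution, from which we sample a dense set.
\end{description}

\subsection{Preliminaries}

All random variables take finitely many values, and $\I$ denotes mutual information. We write $x_{<i}$ for $(x_1,\dots,x_{i-1})$. If $x$ takes values in a specified set $A$, its \emph{deficiency} given $z$ is
\[\df(x\mid z)=\log|A|-\Ent(x\mid z)\ge0.\]
For a tuple we use the product of the specified sets, so deficiency satisfies the chain rule.

\begin{lemma}\label{lem:sample}
Let $s\ge4k^2/\eps$ and $w>0$. Let $x_1,\dots,x_s$ be independent random vertices of a $k$-graph $G$, each taking every value with probability at most $1/w$. Suppose that the expected fraction of $k$-sets $J\subseteq[s]$ for which $\{x_j:j\in J\}$ is not an edge is at most $\eps/4$. Then $G$ has an $\eps$-dense set of size at least $\eps w/(16ks)$.
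\end{lemma}

\begin{proof}
Let $t=\lfloor\eps w/(4ks)\rfloor$. If $t=0$, a single vertex will do. Otherwise take $t$ independent samples of each $x_i$, and choose $k$ of these $st$ samples at random. Two of them come from the same $x_i$ with probability at most $k^2/s\le\eps/4$. If this does not happen, they fail to form an edge with probability at most $\eps/4$. The probability that one of them has the same value as any other sample is at most $kst/w\le\eps/4$.

So for some outcome, the set $X$ of sampled vertices spans at least $(1-\eps)\binom{st}{k}$ distinct edges. Since $|X|\le st$, it is $\eps$-dense, and $|X|\ge st/2\ge\eps w/(16k)$.
\end{proof}

\subsection{A test graph}

For each large $m$, fix a graph $\Gamma_m$ on $[m]$ in which every set $U$ of size at least $\sqrt m$ spans between $0.2|U|^2$ and $0.3|U|^2$ edges. The random graph $G(m,1/2)$ has this property with high probability, by Chernoff's inequality and a union bound.

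In any such $U$, at least $|U|/5$ vertices have at least $|U|/5$ neighbours in $U$, and the same is true for non-neighbours. Choosing vertices one at a time, we see that
\begin{equation}\label{eq:count}
\text{if $|U|\ge5^\ell\sqrt m$, then $U$ contains at least $5^{-\ell^2}|U|^\ell$ ordered $\ell$-cliques,}
\end{equation}
and the same bound holds for ordered independent $\ell$-sets. Say that a $k$-graph on $[m]$ \emph{extends} $\Gamma_m$ if every $k$-clique of $\Gamma_m$ is one of its edges.

\begin{lemma}\label{lem:test}
Suppose that $\cG$ satisfies (ii) or (iii), and let $\eps_0\in(0,1/2]$. There are infinitely many $m$ such that every member of $\cG$ extending $\Gamma_m$ has an $\eps_0$-dense set of size greater than $m^{2/3}$.
\end{lemma}

\begin{proof}
Cliques of $\Gamma_m$ are cliques of every extension. Under (iii), the lemma therefore follows from \eqref{eq:count} for all large $m$.

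Under (ii), let $\ell=\lfloor(\log_5m)/6\rfloor$. By \eqref{eq:count}, $\Gamma_m$ has at least $m^{5\ell/6}$ ordered $\ell$-cliques, while a set of size at most $m^{2/3}$ contains at most $m^{2\ell/3}$ of them. So an aggregator consisting of such sets has at least $m^{\ell/6}\ge m^{(\log m)/100}$ members when $m$ is large. For infinitely many $m$, (ii) provides a smaller aggregator, which must contain a larger set.
\end{proof}

\subsection{Finding a dense set}

We use the entropy method familiar from work on Sidorenko's conjecture \cite{Sz}, followed by a simple mean-field approximation (compare \cite{CD}).

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Let $s=\lceil4k^2/\eps\rceil$ and $\eps_0=5^{-s^2}\eps/32$. Take a sufficiently large $m$ from Lemma~\ref{lem:test}, and put $\Gamma=\Gamma_m$, $r=m$ and $\lambda=(m+1)/\eps_0$. Let $\eta$ be sufficiently small in terms of these constants. Consider an $(\eta,w)$-free $m$-tuple $(y_1,\dots,y_m)$ with sets $A_t$, and write $e_t=e(A_t)$.

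Let $n_t$ be the largest power of two not exceeding $e_1/e_t$. Form a rooted tree with levels $1,\dots,m$ in which each node at level $t<m$ has $n_{t+1}/n_t$ children. Thus level $t$ has $n_t$ nodes. Let $\Omega$ be the set of maps that send the nodes of each level $t$ into $A_t$ and satisfy the following constraint: on every path from the root to a leaf, any $k$ nodes whose levels form a clique of $\Gamma$ are mapped onto an edge of $G$.

We can generate an element of $\Omega$ from the root downwards. Independently for each node at level $t$, sample its value from the law of $y_t$ given that $y_{<t}$ equals the values of its ancestors. Computing the entropy of this random map gives
\[\log|\Omega|\ge\sum_tn_t\Ent(y_t\mid y_{<t})\ge\sum_tn_t\log|A_t|-m\eta e_1.\]
So a uniformly random $\phi\in\Omega$ has deficiency at most $m\eta e_1$.

Fix one path from the root to a leaf, and let $x_1,\dots,x_m$ be the values of $\phi$ along it. Given the values at all other nodes, $x_t$ is uniform on some set $C_t\subseteq A_t$. Given the first $t-1$ levels, the restrictions of $\phi$ to the $n_t$ subtrees rooted at level $t$ are independent. By symmetry, each has conditional deficiency at most $m\eta e_1/n_t\le2m\eta e_t$. The chain rule now gives $\bE\log(|A_t|/|C_t|)\le2m\eta e_t$, and Markov's inequality yields
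\begin{equation}\label{eq:flexible}
\bP\big(|C_t|<w2^{e_t/2}\big)\le4m\eta.
\end{equation}
In particular $\bP(x_i=x_j)\le4m\eta+2^{-1/(2\eta)}$ for $i\ne j$. Hence, with probability at least $1/2$, the vertices $x_1,\dots,x_m$ are distinct and induce a member of $\cG$ extending $\Gamma$.

For $Y\subseteq[m]$, let $f_Y(\phi)$ be the fraction of $k$-sets $J\subseteq Y$ for which $\{x_j:j\in J\}$ is not an edge. By Lemma~\ref{lem:test} and the pigeonhole principle, there is a fixed $Y$ with $|Y|>m^{2/3}$ and $\bP(f_Y\le\eps_0)\ge2^{-m-1}$. Define a new distribution by
\[\bP^*(\phi)=N^{-1}2^{-\lambda f_Y(\phi)}\bP(\phi),\qquad N=\bE\,2^{-\lambda f_Y}\ge2^{-2m-2}.\]
Then $\bP^*\le2^{2m+2}\bP$. By Jensen's inequality, $2^{\lambda\bE^*f_Y}\le\bE^*2^{\lambda f_Y}=1/N$, so $\bE^*f_Y\le2\eps_0$.

The average of $f_I$ over all $s$-sets $I\subseteq Y$ is $f_Y$, and at least a $5^{-s^2}$-fraction of these sets are independent in $\Gamma$. So some independent $s$-set $I\subseteq Y$ satisfies $\bE^*f_I\le\eps/16$.

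Now condition on all values of $\phi$ except $(x_i)_{i\in I}$. No constraint involves two of these variables. Hence the conditioning determines the sets $C_i$ for $i\in I$, and the possible values of $(x_i)_{i\in I}$ form the product $\prod_{i\in I}C_i$. By \eqref{eq:flexible}, with $\bP^*$-probability at least $1/2$ we have $|C_i|\ge w2^{e_i/2}\ge w2^\lambda$ for all $i\in I$. Fix a value of the conditioning for which this holds and for which the conditional expectation of $f_I$ is at most $\eps/8$.

Sorting the $k$-subsets of $Y$ by their intersection with $I$, we can write
\[\lambda f_Y=\text{constant}+\sum_{i\in I}u_i(x_i)+\xi,\qquad 0\le u_i\le\lambda.\]
Here $\xi$ accounts for the $k$-sets with at least two elements in $I$. Thus $0\le\xi\le\lambda s^2k^2/|Y|^2\le1$, because $|Y|^2>m^{4/3}$ and $m$ is large.

Let $\mu_i$ be the distribution on $C_i$ proportional to $2^{-u_i}$. It gives each vertex probability at most $2^\lambda/|C_i|\le1/w$. The product of the $\mu_i$ is at most twice the conditional distribution under $\bP^*$, so $f_I$ has expectation at most $\eps/4$ under this product. Lemma~\ref{lem:sample} finishes the proof.
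\end{proof}

\section{Containers for families with no free tuple}\label{sec:containers}

Here we prove Theorem~\ref{thm:containers}. Fix $r,\eta,w$ and a nonempty family $\cQ$ as in its statement, and let $V$ be the ground set. Implicit constants depend only on $r$ and $\eta$. Again there are three steps.

\begin{description}
\item[Step 1.] Reduce the excess $e$ of a container by a large factor using only $O(e)$ bits. This leaves over $O(w)$ elements, which take $O(\log n)$ bits to cover, so we can afford only boundedly many such leftovers.
\item[Step 2.] Given a random member of $\cQ$, either shrink its container cheaply, or select boundedly many of its elements which remain almost uniform after any cheap conditioning.
\item[Step 3.] Optimise over bounded chains of containers equipped with such elements. Since there is no free tuple, a long chain contains information shared by many levels, and revealing this information improves the chain.
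\end{description}

Put $\alpha=\eta/(4r^2)$. We use the hypothesis only through the following claim.

\begin{claim}\label{claim:def}
Let $e(A_1)\ge\dots\ge e(A_r)\ge1/\alpha$. Let $x_i\in A_i$ be random elements which, with probability at least $3/4$, all lie in a common member of $\cQ$. Then $\df(x_i\mid x_{<i})\ge\alpha e(A_i)$ for some $i$.
\end{claim}

\begin{proof}
Suppose not. For an event $\mathcal E$ of probability $p$ we have
\[\Ent(x_i\mid x_{<i})\le1+p\,\Ent(x_i\mid x_{<i},\mathcal E)+(1-p)\log|A_i|,\]
and so $p\cdot\df(x_i\mid x_{<i},\mathcal E)\le2\alpha e(A_i)$. Taking $\mathcal E=\{x_i=x_j\}$ with $j<i$ shows that this event has probability at most $2\alpha$. Hence, with probability at least $1/2$, the $x_i$ are distinct and lie in a member of $\cQ$. Conditioning on this event gives an $(\eta,w)$-free tuple, since $4\alpha\le\eta$.
\end{proof}

\subsection{A single scale}

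The next proof rests on the fact that a large intersection of several typical sets has a cheap approximate description. Related statements about extracting common information appear in \cite{Rom}.

\begin{lemma}\label{lem:scale}
There is $b=b(r,\eta)\ge1/\alpha$ such that for every $L\ge1$ there is $C_L=C_L(r,\eta)$ with the following property. For every $A\subseteq V$ there is a map assigning to each $Q\in\cQ$ a set $A^Q\subseteq A$, such that
\begin{itemize}
\item the map takes at most $2^{be(A)}$ values, and $e(A^Q)\le\max\{e(A)/L,b\}$;
\item each set $(Q\cap A)\setminus A^Q$ is contained in one of at most $n^{C_L}$ fixed sets of size at most $C_Lw$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to prove the following when $K=|A|/w$ exceeds a large constant: every $Q\cap A$ lies in the union of one of $K^{O(1)}$ subsets of $A$ of size at most $K^{1-\alpha/5}w$ and one of $n^{O(1)}$ sets of size $O(w)$. Indeed, we can then iterate until the excess is at most $\max\{e(A)/L,b\}$. This takes $O(1+\log L)$ rounds, and the excesses met on the way sum to $O(e(A))$.

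Let $\theta=K^{-\alpha/4}$, $p=\lceil8/\alpha\rceil$ and $q=pr^3+1$. Call a tuple in $A^r$ \emph{heavy} if its entries lie in a member of $\cQ$. Recursively, a shorter tuple $s$ is heavy if $(s,v)$ is heavy for at least $\theta^2|A|$ elements $v$. The empty tuple is not heavy, since otherwise choosing heavy extensions uniformly would contradict Claim~\ref{claim:def}.

For $s$ of length less than $r$, let $N(s)=\{v:(s,v)\text{ is heavy}\}$ if $s$ is not heavy, and let $N(s)=\emptyset$ otherwise. Then $|N(s)|\le\theta^2|A|$, and
\begin{equation}\label{eq:heavy}
\text{every heavy $(x_1,\dots,x_r)$ satisfies $x_i\in N(x_{<i})$ for some $i$.}
\end{equation}

\smallskip\noindent\emph{Covering typical intersections.}
Fix $0\le j<r$. For a tuple $y$, let $\pi(y)$ be the fraction of $s\in A^j$ for which $N(s)$ contains all entries of $y$. Put $B(y)=\{v\in A:\pi(y,v)>\theta\pi(y)\}$. As $\sum_v\pi(y,v)\le\theta^2|A|\pi(y)$, we have $|B(y)|\le\theta|A|$.

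Let $Y_1,\dots,Y_q$ be independent sequences, each of $\lceil K^2\rceil$ independent uniform elements of $A$. Given $\mathbf s=(s_1,\dots,s_p)\in(A^j)^p$, put $X_{\mathbf s}=\bigcap_iN(s_i)$ and run the following procedure for $i=1,\dots,q$. If $|X_{\mathbf s}\setminus B(y_{<i})|<w$, stop and call $\mathbf s$ \emph{good}. Otherwise let $y_i$ be the first term of $Y_i$ in $X_{\mathbf s}\setminus B(y_{<i})$, giving up if there is none.

We give up with probability at most $q\exp(-K)$. A given $y\in A^q$ is produced with probability at most $w^{-q}$, and only if its entries lie in $X_{\mathbf s}$ and $\pi(y)\le\theta^q$. For uniform $\mathbf s$, the entries of $y$ lie in $X_{\mathbf s}$ with probability $\pi(y)^p$. So the expected fraction of $\mathbf s$ that are not good is at most
\[q\exp(-K)+|A|^qw^{-q}\theta^{pq}\le2K^{-q}.\]
For each $j$, fix sequences $Y_i$ achieving this bound. Every good $\mathbf s$ then satisfies $X_{\mathbf s}\subseteq B_{\mathbf s}\cup R_{\mathbf s}$, where $|R_{\mathbf s}|<w$ and $B_{\mathbf s}$ is one of $K^{O(1)}$ sets of size at most $\theta|A|$.

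\smallskip\noindent\emph{Counting bad sequences.}
For a sequence $x$ in $A$ of length less than $q$, let $B_x$ and $R_x$ be the unions of $B_{\mathbf s}$ and of $R_{\mathbf s}$, respectively, over all good $\mathbf s$ formed by $p$ subsequences of $x$ with pairwise disjoint index sets. Empty subsequences are allowed. Call $x$ \emph{escaping} if $x_t\notin B_{x_{<t}}\cup R_{x_{<t}}$ for all $t$. Call it \emph{bad} if it is escaping, has length $q-1$, and lies in a member of $\cQ$.

We claim that for every bad $x$ there are an index $t$ and $p$ disjoint subsequences $s_1,\dots,s_p$ of $x_{<t}$, of a common length $j<r$, with $x_t\in\bigcap_iN(s_i)$. Suppose otherwise. For each $t$, taking a maximal disjoint collection for each length gives fewer than $pr^2$ earlier indices which meet every subsequence $s$ of $x_{<t}$ with $x_t\in N(s)$. Join $t$ to these indices. The resulting graph on $pr^3$ vertices is $pr^2$-colourable, so it has an independent set of size $r$. The corresponding subsequence violates \eqref{eq:heavy}, which proves the claim.

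Since $x$ is escaping, the tuple $(s_1,\dots,s_p)$ just found is not good. Disjoint subsequences of a uniformly random sequence are independent and uniform. So the number of bad sequences is $O(K^{-q}|A|^{q-1})<w^{q-1}$.

\smallskip\noindent\emph{The containers.}
Call a sequence of length $q-1$ \emph{rich} if it is bad, and a shorter one rich if it has at least $w$ rich extensions by one element. The empty sequence is not rich. Given $Q$, take a longest escaping sequence $x$ in $Q\cap A$ which is not rich. It has length less than $q-1$. Every $v\in(Q\cap A)\setminus(B_x\cup R_x)$ makes $(x,v)$ rich, and fewer than $w$ elements of $A$ do so. Finally, $|R_x|=O(w)$, and $B_x$ is one of $K^{O(1)}$ sets of size $O(\theta|A|)\le K^{1-\alpha/5}w$.
\end{proof}

\subsection{Selecting robust elements}

Fix an integer $m\ge1$. Let $Q$ be a random member of $\cQ$, let $S$ be another random variable, and let $F=(v_1,\dots,v_m)$ be a random element of $A^m$. We measure the robustness of $F$ by
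\[\beta(F\mid S)=\frac{e(A)}m\sum_{i}\bP(v_i\notin Q)+\sup_\sigma\Big[\frac1m\sum_i\df(v_i\mid\sigma)-\I(\sigma;F\mid S)-\frac2m\I(\sigma;S,F)\Big].\]
The supremum is over all random variables $\sigma$ jointly distributed with $(S,F)$. Taking $\sigma$ constant gives
\begin{equation}\label{eq:beta}
\beta(F\mid S)\ge\frac1m\sum_i\big(\df(v_i)+e(A)\,\bP(v_i\notin Q)\big)\ge0.
\end{equation}

\begin{lemma}\label{lem:robust}
Let $\delta\in(0,1)$, let $A\subseteq V$ have excess $e\ge2/\delta$, and let $Q,S$ be as above. After extending the probability space, one of the following holds.
\begin{itemize}
\item[(a)] There are a random variable $z$ with $\I(z;Q,S)\le3m^2e$, and sets $B(z)\subseteq A$ and $R(z,S)$ of sizes at most $w2^{(1-\delta)e}$ and $w2^{-e}$, such that $Q\cap A\subseteq B(z)\cup R(z,S)$ with probability at least $\delta$.
\item[(b)] There is a random $F=(v_1,\dots,v_m)\in A^m$ with $\beta(F\mid S)\le3\delta e$ and $\I(v_i;S)\le3e$ for all $i$.
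\end{itemize}
\end{lemma}

\begin{proof}
Assume that (a) fails. We construct $v_1,\tau_1,v_2,\tau_2,\dots$ in turn, ensuring that $\I(\tau_i;Q,S\mid\tau_{<i})\le3me$. Suppose we have reached $v_i$, and put $z=\tau_{<i}$, so that $\I(z;Q,S)\le3m^2e$.

Consider randomised rules which, given $(Q,S,z)$, either select an element of $Q\cap A$ or select nothing. We require that every $v$ is selected with probability at most $2^{-(1-\delta)e}/w$ given any value of $z$, and at most $2^e/w$ given any value of $(z,S)$. By compactness, some such rule maximises the probability of making a selection. Let $B(z)$ and $R(z,S)$ be the sets of $v$ for which the first and the second constraint, respectively, is tight. Their sizes are as in (a). By maximality, $Q\cap A\subseteq B(z)\cup R(z,S)$ whenever nothing is selected. So this happens with probability less than $\delta$.

Let $v_i$ be the selected element if there is one, and a uniform element of $A$ otherwise. This at most doubles both bounds on the probabilities. Therefore
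\begin{equation}\label{eq:select}
\bP(v_i\notin Q)\le\delta,\qquad\df(v_i\mid z)\le\delta e+1,\qquad\df(v_i\mid z,S)\le2e+1.
\end{equation}
In particular, $\I(v_i;S)$ and $\I(v_i;S\mid z)$ are at most $2e+1\le3e-1$.

Among all $\tau$ jointly distributed with $(z,v_i,S)$, choose $\tau_i$ for which
\begin{equation}\label{eq:tau}
\I(v_i;S\mid z,\tau)+\tfrac1m\I(\tau;v_i,S\mid z)
\end{equation}
is within $1$ of its infimum. Take $\tau_i$ independent of all earlier variables given $(z,v_i,S)$. Comparison with a constant $\tau$ gives $\I(\tau_i;Q,S\mid z)\le\I(\tau_i;v_i,S\mid z)\le3me$, as required.

It remains to bound $\beta(F\mid S)$. Let $\sigma$ be jointly distributed with $(S,F)$. We may take it independent of everything else given $(S,F)$. Write $c=\I(\sigma;S,F)$ and $\ell=\I(\sigma;F\mid S)$. Comparing $\tau_i$ with the pair $(\tau_i,\sigma)$ in \eqref{eq:tau} gives
\[\I(v_i;\sigma\mid\tau_{\le i})-\I(v_i;\sigma\mid\tau_{\le i},S)=\I(v_i;S\mid\tau_{\le i})-\I(v_i;S\mid\tau_{\le i},\sigma)\le\frac cm+1.\]
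Hence $\I(v_i;\sigma\mid\tau_{\le i})\le\ell+c/m+1$. Together with \eqref{eq:select}, this yields
\[\df(v_i\mid\sigma)\le\df(v_i\mid\tau_{<i})+\I(v_i;\sigma\mid\tau_{<i})\le\delta e+2+\I(\tau_i;\sigma\mid\tau_{<i})+\ell+\frac cm.\]
The terms $\I(\tau_i;\sigma\mid\tau_{<i})$ sum to at most $c$. Averaging over $i$, we see that the supremum in the definition of $\beta$ is at most $\delta e+2$. So $\beta(F\mid S)\le2\delta e+2\le3\delta e$.
\end{proof}

\subsection{Chains and their potential}

Choose constants in the following order:
\begin{gather*}
Z=3r+4,\qquad\delta=\frac{\alpha}{4r(Z+1)},\qquad\Lambda=1+r+\frac2\delta,\qquad T=\Big\lceil\frac{4r^r}{\alpha}\big(\Lambda(Z+1)+1\big)\Big\rceil,\qquad m=2T,\\
M=Z+\frac{\Lambda(3m^2+b+1)+1}{\delta^2},\qquad L=2(M+\Lambda b),\qquad E=\max\{Lb,4/\delta\}.
\end{gather*}
For every $A\subseteq V$, fix the map $Q\mapsto A^Q$ given by Lemma~\ref{lem:scale} with this $L$.

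A \emph{chain} of height $h\in\{0,\dots,T\}$ consists of fixed sets $A_1,\dots,A_{h+1}$, with excesses $e_t=e(A_t)$, and jointly distributed random variables $Q\in\cQ$ and $F_t\in A_t^m$ for $t\le h$. Setting $A_0'=V$, we require the following for each $t\le h+1$.
\begin{itemize}
\item[(C1)] The set $A_t^Q$ is almost surely equal to a fixed set $A_t'$.
\item[(C2)] We have $A_t\subseteq A_{t-1}'$. Moreover, $(Q\cap A_{t-1}')\setminus A_t$ is almost surely contained in a set $R_t$ which is a function of $F_{<t}$ and has size at most $w2^{-e_t}$.
\end{itemize}

Below, $x_t$ stands for one of the $m$ coordinates of $F_t$, and $x_J=(x_j)_{j\in J}$. The symbol $\operatorname{avg}$ denotes the average over all choices of these coordinates. The choices are fixed inside each information term. Define $\beta_t=\beta(F_t\mid F_{<t})$ and
\[\psi_t=\sum_{\substack{J\subseteq[t-1]\\|J|<r}}T^{-|J|}\operatorname{avg}\I(x_t;F_{<t}\mid x_J),\qquad g_t(\sigma)=\sum_{\substack{J\subseteq[t-1]\\|J|<r}}T^{-|J|}\operatorname{avg}\I(x_t;\sigma\mid x_J).\]
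The weights $T^{-|J|}$ sum to at most $r$, and $x_J$ is a function of $F_{<t}$. Hence
\begin{equation}\label{eq:psi}
\operatorname{avg}\I(x_t;F_{<t})\le\psi_t\le r\operatorname{avg}\I(x_t;F_{<t}).
\end{equation}
The \emph{potential} of the chain is
\[\Phi=\log|\cQ|-\Ent(Q)+M\sum_{t=1}^{h+1}e_t+\sum_{t=1}^h\Big(\psi_t+\frac{\beta_t}\delta-Ze_t\Big).\]
As $M\ge Z$, we have $\Phi\ge\log|\cQ|-\Ent(Q)\ge0$. Conditioning on the value of a random variable turns a chain into another chain. The next lemma controls the effect on $\Phi$, and its proof uses neither (C1) nor (C2).

\begin{lemma}\label{lem:condition}
Let $\sigma$ be a random variable and let $c=\I(\sigma;Q,F_{\le h})$. If we condition on the value of $\sigma$, the expected potential is at most $\Phi+\Lambda c-\sum_{t\le h}g_t(\sigma)$.
\end{lemma}

\begin{proof}
Put $\ell_t=\I(\sigma;F_t\mid F_{<t})$, so that $\sum_t\ell_t\le c$. In expectation, $\Ent(Q)$ decreases by at most $c$. The identity
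\[\I(x_t;F_{<t}\mid x_J,\sigma)=\I(x_t;F_{<t}\mid x_J)+\I(x_t;\sigma\mid F_{<t})-\I(x_t;\sigma\mid x_J)\]
shows that $\psi_t$ increases by at most $r\ell_t-g_t(\sigma)$.

The first term of $\beta_t$ is unchanged in expectation. For the second, choose a nearly optimal variable $\sigma'$ for each value of $\sigma$, and use $(\sigma,\sigma')$ in the original supremum. By the chain rule, the expected increase of $\beta_t$ is at most $\ell_t+2c/m$. Summing these bounds and using $2h\le m$ proves the lemma.
\end{proof}

\subsection{Finishing the proof}

\begin{proposition}\label{prop:optimal}
If the potential of a chain is within $1$ of the infimum over all chains, then $e_{h+1}\le E$.
\end{proposition}

\begin{proof}
Suppose that $e:=e_{h+1}>E$. We find a chain whose potential is smaller by more than $1$.

\smallskip\noindent\emph{Case 1: $h<T$.} Apply Lemma~\ref{lem:robust} with $A=A_{h+1}$ and $S=F_{\le h}$.

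If (a) holds, condition on $z$ and on whether $Q\cap A\subseteq B(z)\cup R(z,S)$. Whenever this containment holds, replace $A_{h+1}$ by $B=B(z)$, add $R(z,S)$ to $R_{h+1}$, and condition further on $B^Q$. The last conditioning restores (C1), and $\Ent(B^Q)\le be$. Property (C2) is preserved because $2w2^{-e}\le w2^{-(1-\delta)e}\le w2^{-e(B)}$. With probability at least $\delta$, the excess $e_{h+1}$ falls by at least $\delta e$. By Lemma~\ref{lem:condition}, the expected change of potential is at most
\[\Lambda(3m^2+1+b)e-M\delta^2e\le-e.\]

If (b) holds, increase the height by setting $F_{h+1}=F$, $A_{h+2}=A_{h+1}'$ and $R_{h+2}=\emptyset$. Then condition on $A_{h+2}^Q$ to obtain (C1). By \eqref{eq:psi},
\[\psi_{h+1}+\beta_{h+1}/\delta-Ze\le3re+3e-Ze=-e\]
before this conditioning. Also $e_{h+2}\le e/L$, since $e>Lb$. So the expected change of potential is at most $-e+(M+\Lambda b)e/L=-e/2$.

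In both cases some outcome lowers the potential by more than $1$.

\smallskip\noindent\emph{Case 2: $h=T$.} For $t\le T$, truncating the chain to height $t-1$ lowers the potential by at least $\psi_t+\beta_t/\delta-Ze_t$. Hence
\begin{equation}\label{eq:bounded}
\psi_t+\beta_t/\delta\le(Z+1)e_t\qquad\text{for all }t\le T.
\end{equation}
Call a coordinate $v$ of $F_t$ \emph{typical} if $\df(v)+e_t\bP(v\notin Q)\le\alpha e_t/2$. By \eqref{eq:beta}, \eqref{eq:bounded} and the choice of $\delta$, at most a $1/(2r)$-fraction of the coordinates of $F_t$ are not typical.

Choose levels $t_1<\dots<t_r$ in $[T]$ uniformly at random, and a random coordinate $x_{t_i}$ of each $F_{t_i}$. With probability at least $1/2$, all these coordinates are typical. For any such choice they all lie in $Q$ with probability at least $3/4$. The sets $A_t$ are nested and have excess greater than $1/\alpha$, so Claim~\ref{claim:def} gives an $i$ with
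\[\I(x_{t_i};x_{t_1},\dots,x_{t_{i-1}})\ge\alpha e_{t_i}-\df(x_{t_i})\ge\alpha e_{t_i}/2.\]
By the chain rule, averaging over the choices gives
\[\bE\sum_{j<i}\frac{\I(x_{t_i};x_{t_j}\mid x_{t_1},\dots,x_{t_{j-1}})}{e_{t_i}}\ge\frac\alpha4.\]
A term with $\{t_1,\dots,t_{j-1}\}=J$, $t_j=t$ and $t_i=u$ occurs with probability at most $(r/T)^{|J|+2}\le r^rT^{-|J|-2}$. Consequently
\[\frac{r^r}{T^2}\sum_{u\le T}\frac1{e_u}\operatorname{avg}\sum_{t<u}g_t(x_u)\ge\frac\alpha4.\]
By the choice of $T$, some $u$ satisfies $\operatorname{avg}\sum_{t<u}g_t(x_u)\ge(\Lambda(Z+1)+1)e_u$. On the other hand, \eqref{eq:psi} and \eqref{eq:bounded} give $\operatorname{avg}\I(x_u;F_{<u})\le(Z+1)e_u$. So some coordinate $y$ of $F_u$ satisfies
\[\sum_{t<u}g_t(y)-\Lambda\I(y;F_{<u})\ge e_u.\]

We now take a conditionally independent copy, as in the work of Zhang and Yeung \cite{ZY}. Let $\sigma$ have the same joint distribution with $F_{<u}$ as $y$, and let it be independent of everything else given $F_{<u}$. Then $\I(\sigma;Q,F_{\le T})=\I(y;F_{<u})$, and $g_t(\sigma)=g_t(y)$ for $t<u$. The remaining terms $g_t(\sigma)$ are nonnegative. By Lemma~\ref{lem:condition}, conditioning on some value of $\sigma$ lowers the potential by at least $e_u>1$.
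\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:containers}]
Take $Q$ uniform in $\cQ$, put $A_1=V$, and condition on the most likely value of $V^Q$. This gives a chain of height $0$ with potential at most $(M+b)\log n$. Hence a chain as in Proposition~\ref{prop:optimal} has potential $O(\log n)$. In that chain $\Ent(Q)\ge\log|\cQ|-O(\log n)$, so the support of $Q$ contains at least $n^{-O(1)}|\cQ|$ sets.

By (C1) and (C2), almost surely
\[Q\subseteq A_{h+1}\cup\bigcup_{t\le h+1}R_t\cup\bigcup_{t\le h}\big((Q\cap A_t)\setminus A_t^Q\big).\]
Here $|A_{h+1}|\le2^Ew$. The sets $R_t$ have size at most $w$ and are determined by $F_{\le h}$, which takes at most $n^{mT}$ values. Each of the last $h$ sets lies in one of $n^{C_L}$ sets of size at most $C_Lw$. By the pigeonhole principle, a single set of size $O(w)$ contains at least an $n^{-C'}$-fraction of the members of $\cQ$, where $C'=C'(r,\eta)$.

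Subfamilies of $\cQ$ also have no free tuple, so we can remove the covered members and repeat. Since $|\cQ|\le2^n$, nothing remains after $n^{C'+1}$ rounds.
\end{proof}

\section{The dichotomy and its applications}

We need one elementary container step, whose proof we include for completeness.

\begin{lemma}\label{lem:basic}
Let $G$ be a $k$-graph on $n\ge2$ vertices and let $\rho=\eps/k^{k+1}$. If $X\subseteq V(G)$ is not $\eps$-dense, then the cliques in $X$ are covered by at most $n^k$ subsets of $X$, each of size at most $(1-\rho)|X|$. Consequently, $G$ has an $\eps$-aggregator of size $n^{O_{k,\eps}(\log n)}$.
\end{lemma}

\begin{proof}
Call a tuple in $X^k$ \emph{marked} if its entries are distinct and do not form an edge. Call a shorter tuple marked if it has at least $\rho|X|$ marked extensions by one vertex. There are more than $\eps(|X|/k)^k=k\rho|X|^k$ marked $k$-tuples. If the empty tuple were unmarked, each of these would have an unmarked prefix followed by a marked one, which allows at most $k\rho|X|^k$ tuples. So the empty tuple is marked.

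Given a clique in $X$, take a longest marked tuple with entries in it. This tuple has length less than $k$, and the clique avoids the at least $\rho|X|$ vertices that give marked extensions. This proves the first statement, and the second follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (i) implies (ii), and (iv) implies (iii). Assume that (ii) or (iii) holds. We prove (i) and (iv). Fix $\eps$, and take $r$ and $\eta$ from Proposition~\ref{prop:dense}.

For (i), let $D$ be a largest $\eps$-dense set in an $n$-vertex $G\in\cG$, and put $w=2|D|/\eta$. By Proposition~\ref{prop:dense}, the cliques of $G$ have no $(\eta,w)$-free $r$-tuple. By Theorem~\ref{thm:containers}, they are covered by $n^{O(1)}$ sets of size $O(|D|)$. After a bounded number of rounds of Lemma~\ref{lem:basic}, we have $n^{O(1)}$ sets, each of which is $\eps$-dense or has size at most $\eps|D|$.

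Following \cite{BCMST}, we replace each set $X$ of the second kind by $X\cup D$. At most a $k\eps$-fraction of the $k$-subsets of $X\cup D$ meet $X\setminus D$, so at most a $(k+1)\eps$-fraction are non-edges. As $\eps$ is arbitrary, (i) follows.

For (iv), suppose that $G$ has at least $\gamma n^r$ cliques of size $r$, and put $w=(\gamma/2)^{1/\eta}n$. If $w<1$, a single vertex is a large enough dense set. Otherwise, a uniformly random ordered $r$-clique has deficiency at most $\log(1/\gamma)\le\eta\, e(V(G))$. It is therefore $(\eta,w)$-free, with all $A_i$ equal to $V(G)$. So $G$ has an $\eps$-dense set of size at least $\eta w\ge(\gamma/2)^{2/\eta}n$.

Finally, if (ii) fails for some $\eps$, then $\agg_\cG(n,\eps)\ge n^{(\log n)/100}$ for all large $n$, and the same holds for every smaller $\eps$. Lemma~\ref{lem:basic} gives the matching upper bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:links}]
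We use the following regularity lemma of Chernikov and Towsner \cite{CT}; see Gishboliner, Shapira and Wigderson \cite{GSW} for a quantitative form. For all $k,d$ and $\xi>0$ there is $N$ such that every $n$-vertex $k$-graph whose links have VC-dimension at most $d$ has a vertex partition into at most $N$ parts with this property: some union of \emph{boxes}, that is, products of $k$ parts, differs from the set of ordered edges in at most $\xi n^k$ tuples. (To obtain this from the $k$-partite version, apply it to $k$ copies of the vertex set and take the common refinement.)

We verify (iii) with $r=\lceil4k^2/\eps\rceil$. Given $\gamma$, choose $\xi$ with $\sqrt\xi\le\eps/4$ and $r^k(k+2)\sqrt\xi<\gamma$. Call a box \emph{full} if its sides have size at least $\xi n/N$ and at least a $(1-\sqrt\xi)$-fraction of its tuples are edges. At most $(\xi+\sqrt\xi+k\xi)n^k$ ordered edges lie outside the full boxes. So if there are $\gamma n^r$ cliques of size $r$, one of them has all its ordered edges in full boxes.

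Let $x_1,\dots,x_r$ be independent and uniform on the parts containing the vertices of this clique. Lemma~\ref{lem:sample}, with $w=\xi n/N$, gives an $\eps$-dense set of linear size.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:F} and~\ref{cor:graphs}]
For the first, associate with each graph in $\mathcal C$ the $k$-graph of those $k$-sets which do not induce $F$. These $k$-graphs form a hereditary family, and their cliques are the induced-$F$-free sets, so Theorem~\ref{thm:main} applies.

For the second, it is proved in \cite{BCMST} that $n$-vertex graphs with no induced $H$ have $\eps$-aggregators of size $n^{O_{H,\eps}(\log\log n)}$. Thus (ii) holds.
\end{proof}

\section{Concluding remarks}

We have shown that, in every uniformity, hereditary families have aggregators of either polynomial size or size $n^{\Theta(\log n)}$. The proof of Theorem~\ref{thm:containers} optimises over probability distributions on the family being covered, and it gives no efficient algorithm. It would be interesting to know whether aggregators can be constructed in polynomial time whenever (i) holds.

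For graphs, the only hereditary family that fails (i) is the family of all graphs. For $k\ge3$ there are others, such as the $k$-graphs formed by the $k$-cliques of graphs. Condition (iii) characterises them, but we do not have an explicit list of the minimal ones. The role of the graph $\Gamma_m$ in Section~\ref{sec:dense} suggests that they all arise from colourings of pairs.

\begin{thebibliography}{99}
\bibitem{ABJ} N. Alon, S. Basu, S. Jain, H. Kaplan, J. \L\k{a}cki and B. D. Sullivan, Aggregating maximal cliques in real-world graphs, arXiv:2512.03960.
\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, Independent sets in hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.
\bibitem{BBCD} R. Bourneuf, M. Buci\'c, L. Cook and J. Davies, On polynomial degree-boundedness, \emph{Advances in Combinatorics} (2024).
\bibitem{BCMST} R. Bourneuf, A. Crane, D. McKellips, B. D. Sullivan and S. Thomass\'e, Clique aggregation in hereditary graph classes, arXiv:2612.27179.
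\bibitem{CD} S. Chatterjee and A. Dembo, Nonlinear large deviations, \emph{Adv. Math.} 299 (2016), 396--450.
\bibitem{CT} A. Chernikov and H. Towsner, Hypergraph regularity and higher arity VC-dimension, arXiv:2010.00726.
\bibitem{GH} A. Gir\~ao and Z. Hunter, Induced subdivisions in $K_{s,s}$-free graphs with polynomial average degree, \emph{Int. Math. Res. Not.} (2025).
\bibitem{GSW} L. Gishboliner, A. Shapira and Y. Wigderson, Is it easy to regularize a hypergraph with easy links?, preprint (2025).
\bibitem{HMST} Z. Hunter, A. Milojevi\'c, B. Sudakov and I. Tomon, K\H{o}v\'ari--S\'os--Tur\'an theorem for hereditary families, \emph{J. Combin. Theory Ser. B} (2025).
\bibitem{KW} D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles, \emph{Discrete Math.} 41 (1982), 167--172.
\bibitem{Rom} A. Romashchenko, Clustering with respect to the information distance, \emph{Theoret. Comput. Sci.} 929 (2022), 164--171.
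\bibitem{ST} D. Saxton and A. Thomason, Hypergraph containers, \emph{Invent. Math.} 201 (2015), 925--992.
\bibitem{Sz} B. Szegedy, An information theoretic approach to Sidorenko's conjecture, arXiv:1406.6738.
\bibitem{ZY} Z. Zhang and R. W. Yeung, On characterization of entropy function via information inequalities, \emph{IEEE Trans. Inform. Theory} 44 (1998), 1440--1452.
\end{thebibliography}

\end{document}
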